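\documentclass[12pt]{article}

\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{\bf A staged construction for multicolour Ramsey graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rowley's template construction compounds two linear Ramsey graphs. When iterated, it gives lower bounds for $R_r(k)$ that are exponential in the number of colours $r$. In 2026 OpenAI showed that the true growth is superexponential, with $R_r(3)\ge r^{(1/3-o(1))r}$.

This paper raises the exponent from $1/3$ to $1/2$. As in OpenAI's construction, each vertex gives up its colours in stages, and each edge is coloured by the outcome of a guessing game between its ends. The gain comes from allowing a guess to depend on everything that happened at earlier stages. For all large $r$ we obtain
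\[
R_r(3)>\left(\frac{\sqrt r}{24(\ln r)^{5/2}}\right)^{r}.
\]

A compound form of the construction gives $R_r(4)\ge r^{(3/4-o(1))r}$, and improved exponents follow for every fixed $k\ge3$. We also show that $1/2$ is the best exponent attainable by triangle-free colourings of this staged kind. The colourings are not linear.
\end{abstract}

\section{Introduction}

The subject of this paper is the growth of the classical multicolour Ramsey numbers when the size of the forbidden clique is fixed and the number of colours increases.

By a {\it Ramsey graph} for $K_k$ we mean a complete graph whose edges are coloured so that no copy of $K_k$ is monochromatic. The {\it Ramsey number} $R_r(k)$ exceeds by one the largest order of such a graph with at most $r$ colours.

For many years the best lower bounds for fixed $k$ came from compounding small graphs. Giraud \cite{Giraud} added one colour at a time to a {\it linear} graph, in which the colour of an edge depends only on the difference of its ends. Rowley \cite{Rowley1} compounded two linear {\it prototypes}, and the main theorem of \cite{Rowley2} generalised this by means of a triangle-free template. Writing $\Gamma(k)=\lim_{r\to\infty}R_r(k)^{1/r}$, he deduced that $\Gamma(3)\ge3.273\dots$, together with bounds for several larger $k$. Ageron et al.\ \cite{Ageron} reached $380^{1/5}=3.280\dots$ with a better template, and Bengone et al.\ \cite{Bengone} have since introduced shifted templates. Any fixed template yields only exponential growth.

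In 2026 OpenAI \cite{OpenAI} proved that
\begin{equation}\label{eq:old}
R_r(3)\ge\left(\frac{\kappa\,r^{1/3}}{\ln r}\right)^r
\end{equation}
for an absolute constant $\kappa>0$, so that $\Gamma(k)$ is infinite for every $k\ge3$. Steiner \cite{Steiner} adapted the method to odd cycles. The natural measure of growth is therefore the {\it growth exponent}
\[
\alpha(k)=\liminf_{r\to\infty}\frac{\ln R_r(k)}{r\ln r}.
\]
The bound \eqref{eq:old}, which is the strongest known to us, gives $\alpha(3)\ge1/3$. The factorial upper bound of Greenwood and Gleason \cite{GG} gives $\alpha(3)\le1$. We shall prove that
\[
\alpha(3)\ge\tfrac12\qquad\text{and}\qquad\alpha(4)\ge\tfrac34 .
\]

Our framework is taken from \cite{OpenAI}. There, the vertices are divided recursively into blocks, each block omits a palette of colours, and the palettes of different blocks are kept well apart. An edge between two blocks is coloured by a game in which each end guesses labels of the other. The winning strategy comes from work on hat guessing by Alon, Ben-Eliezer, Shangguan and Tamo \cite{ABST}, and on list decoding by Chakraborty, Radhakrishnan, Raghunathan and Sasatte \cite{CRRS}. With $n$ labels it needs palettes of about $n^2$ colours, ignoring logarithms. There are $n$ levels of recursion, so about $n^3$ colours are used, and this is the source of the exponent $1/3$.

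What is new here is that the guesses are adaptive. A label records the stage at which a colour is given up, and a guess that this happens at stage $i$ may safely depend on all the stages before $i$. We show that palettes of about $n$ colours are then enough. In doing so we use two standard devices, namely the halving argument of on-line learning (see \cite{Littlestone}) and the random ordering associated with the bound of Caro \cite{Caro} and Wei \cite{Wei}.

Section 2 fixes the notation, and section 3 gives the construction. Section 4 derives the bound for $R_r(3)$, and then uses the resulting graph as a prototype to bound $R_r(4)$.

Section 5 tabulates the consequences for larger $k$ and determines the limit of the method for triangles. Section 6 contains some closing remarks.

\section{Definitions and Notation}

We write $[a]=\{1,\dots,a\}$, and the colours are the members of $[r]$. Suppose that $r=nt$.

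A {\it schedule} of {\it type} $(n,t)$ is a map $x:[r]\to[n]$ that takes every value exactly $t$ times. We call $x(c)$ the {\it time} of the colour $c$. The set of all schedules is denoted by $\Pi$, and
\begin{equation}\label{eq:count}
|\Pi|=\frac{r!}{(t!)^n}\ge\frac{(r/e)^r}{t^r}=\Big(\frac ne\Big)^r .
\end{equation}

The $j$th {\it class} of $x$ is $X_j=x^{-1}(j)$. Likewise $Y_j$ and $Y'_j$ are the classes of $y$ and $y'$. The {\it $j$-prefix} of $x$ is the sequence $x|j=(X_1,\dots,X_j)$.

Two distinct schedules $x,y$ {\it split} at stage $j$ if $j$ is least with $X_j\ne Y_j$. A colour $c$ is then {\it admissible} for $x,y$ if it lies in exactly one of $X_j$ and $Y_j$. Equivalently, $x(c)\ne y(c)$ and the smaller of these two times is $j$.

Fix a positive integer $b$, and let $B$ be a set of colours on which $y$ takes at least $b$ values. The {\it signature} of $y$ on $B$ is the sequence
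\[
\big((i_1,c_1),\dots,(i_b,c_b)\big),
\]
where $i_1<\dots<i_b$ are the $b$ smallest values of $y$ on $B$, and $c_l$ is the least colour in $B\cap Y_{i_l}$. The colours $c_l$ are distinct. The entries with time less than $j$ are determined by $B$ and $y|(j-1)$.

Two words of equal length {\it miss} each other if they differ in every position.

We use the standard estimate $\sum_{d\le s}\binom Nd\le(eN/s)^s$ for $1\le s\le N$.

\section{Staged Graph Construction}

We first define the kind of colouring to be built and state the theorem. Three lemmas then provide the vertex set and the two halves of the guessing strategy. Each is stated in a form that can be used again in section 4.

\begin{definition}
An edge-colouring of a complete graph is {\rm staged}, of type $(n,t)$, if its vertices are distinct schedules of that type and the colour of every edge is admissible for its two ends.
\end{definition}

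\begin{theorem}\label{thm:main}
{\rm (Staged Construction Theorem)}\\
Let $n\ge2$, $t$, $s$ and $b$ be positive integers, put $r=nt$, and suppose that
\[
2^b>n^4\qquad\text{and}\qquad 2bn\ln(nr)\le s\le t .
\]
Then there is a staged colouring of type $(n,t)$ with no monochromatic triangle, whose order is at least
\[
\frac{(n/e)^r}{D^n},\qquad\text{where}\quad D=n^b(eb)^t+2^t(er/s)^s .
\]
\end{theorem}

Informally, the edge between $x$ and $y$ is coloured as follows. The vertex $y$ encodes a short signature of itself as a list of guesses at times of $x$. If one guess is right, the corresponding colour is used. If all are wrong, this leaves only a few possibilities for the signature. The vertex $x$ then follows the classes of $y$ in order, always predicting the commonest surviving possibility. Each error at least halves the possibilities, so $x$ soon predicts correctly the time of some colour, and that colour is used.

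The first lemma selects the vertices.

\begin{lemma}\label{lem:select}
For each $y\in\Pi$ and $j\in[n]$, let $\mathcal N_j(y)$ be a family of at most $D$ subsets of $[r]$ of size $t$, one of which is $Y_j$. Let $\mu$ be a non-negative weighting of $\Pi$. Then there are a set $S\subseteq\Pi$ with $\mu(S)\ge D^{-n}\mu(\Pi)$, and a total order $\prec$ on the set of all prefixes, with the following property. If $x,y\in S$ split at stage $j$ and $x|j\prec y|j$, then $X_j\notin\mathcal N_j(y)$.
\end{lemma}

\begin{proof}
Give the prefixes independent uniform random values in $[0,1]$, and let $\prec$ be the order of these values. Put $y$ in $S$ if, for every $j$, the prefix $y|j$ comes first among all prefixes of the form $(Y_1,\dots,Y_{j-1},P)$ with $P\in\mathcal N_j(y)$. The stated property is then immediate.

For a given $y$, each of the $n$ conditions has probability at least $1/D$. They concern prefixes of different lengths, so they are independent. The expectation of $\mu(S)$ is therefore at least $D^{-n}\mu(\Pi)$, and some outcome attains this.
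\end{proof}

When $x,y\in S$ split at $j$ and $x|j\prec y|j$, we call $x$ the {\it leader} and $y$ the {\it follower} of the pair. These roles depend only on the two $j$-prefixes.

The second lemma is a random coding argument of the kind used in \cite{ABST,CRRS,OpenAI}.

\begin{lemma}\label{lem:code}
Let $\Sigma$ be a finite non-empty set, let $A$ be an alphabet of size $q\ge2$, and let $s\ge2q\ln|\Sigma|$ be a positive integer. Then there is a map $F:\Sigma\to A^s$ such that, for every $z\in A^s$, the list
\[
L(z)=\{\sigma\in\Sigma\mid F(\sigma)\text{ misses }z\}
\]
has fewer than $q^2$ members.
\end{lemma}

\begin{proof}
Choose the words $F(\sigma)$ independently and uniformly. The probability that some list has at least $q^2$ members is at most
\[
q^s\,|\Sigma|^{q^2}(1-1/q)^{sq^2}\le\exp\big(s\ln q+sq/2-sq\big)<1,
\]
since $\ln q<q/2$.
\end{proof}

The third lemma provides the adaptive guesses. The second coordinate of an ordered pair is called its {\it label}.

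\begin{lemma}\label{lem:halve}
Let $L$ be a set of sequences of $b$ ordered pairs, such that the labels within each sequence are distinct, and suppose that $|L|^2<2^b$. Then one can assign to each $\sigma\in L$ one of its own labels, $\gamma_L(\sigma)$, so that the following hold.
\begin{enumerate}
\item[\rm(a)] Suppose that $\gamma_L(\sigma)=\gamma_L(\sigma')$ is the label of the $l$th entry of $\sigma$. If $\sigma$ and $\sigma'$ agree in their first $l-1$ entries, then they also agree in the $l$th.
\item[\rm(b)] Suppose that $\sigma,\sigma'\in L$ are the signatures of distinct schedules $y,y'$ on the same set $B$, and that $\gamma_L(\sigma)=\gamma_L(\sigma')=c$. Then $c$ is not admissible for $y,y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi$ be an initial segment of a member of $L$, of length less than $b$ and possibly empty. Among the members of $L$ that begin with $\pi$, choose a most frequent next entry, and call it the {\it prediction} at $\pi$. Say that $\pi$ is {\it fresh} if the label of its prediction is not the label of the prediction at any shorter initial segment of $\pi$.

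Fix $\sigma\in L$. Call an entry of $\sigma$ a {\it success} if it equals the prediction at the segment preceding it, and a {\it failure} otherwise. Each failure at least halves the number of members of $L$ that agree with $\sigma$ so far. Hence there are at most $\log_2|L|<b/2$ failures, and the successes outnumber them.

Consider a success with label $c$ whose preceding segment is not fresh. Then $c$ was the label predicted at some earlier position. The entry of $\sigma$ in that position has a different label, so it is a failure. Different successes have different labels, and so lead in this way to different failures. It follows that some success is preceded by a fresh segment. Let $\gamma_L(\sigma)$ be the label of the first such success.

For (a), let $\pi$ and $\pi'$ be the fresh segments so chosen for $\sigma$ and $\sigma'$. Then $\pi$ consists of the first $l-1$ entries of $\sigma$, so both $\pi$ and $\pi'$ are initial segments of $\sigma'$. Their predictions have the same label and both are fresh, so neither is longer than the other. Thus $\pi=\pi'$, and the prediction there is the $l$th entry of both sequences.

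For (b), suppose that $c$ is admissible. By symmetry we may assume that $y,y'$ split at $j$ and that $y(c)=j<y'(c)$. Then $(j,c)$ is an entry of $\sigma$, say the $l$th. The first $l-1$ entries have times less than $j$, and $y|(j-1)=y'|(j-1)$, so these are also the first $l-1$ entries of $\sigma'$. By (a), $(j,c)$ is an entry of $\sigma'$. This gives $y'(c)=j$, a contradiction.
\end{proof}

We fix one such map $\gamma_L$ for every eligible set $L$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with the vertices. Let $\mathcal N_j(y)$ consist of the sets $P\subseteq[r]$ of size $t$ such that either $y$ takes fewer than $b$ values on $P\setminus Y_j$, or $|P\setminus Y_j|<s$. This family contains $Y_j$.

A set of the first kind lies in the union of at most $b$ classes of $y$, so there are at most $n^b\binom{bt}{t}\le n^b(eb)^t$ of them. A set of the second kind is determined by its parts inside and outside $Y_j$, so there are at most $2^t(er/s)^s$ of them. Hence $|\mathcal N_j(y)|\le D$. Lemma \ref{lem:select}, with all weights equal to one, and \eqref{eq:count} give a set $S$ of the required order.

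Let $\Sigma$ be the set of sequences of $b$ pairs from $[n]\times[r]$ with distinct labels. Since $|\Sigma|\le(nr)^b$, Lemma \ref{lem:code} gives a map $F:\Sigma\to[n]^s$ whose lists all have fewer than $n^2$ members. Since $n^4<2^b$, Lemma \ref{lem:halve} applies to every one of these lists.

Now let $x,y\in S$ split at stage $j$, with leader $x$ and follower $y$, and put $B=X_j\setminus Y_j$. As $X_j\notin\mathcal N_j(y)$, the follower has a signature $\sigma$ on $B$, and $|Y_j\setminus X_j|=|B|\ge s$. Let $a_1<\dots<a_s$ be the $s$ least colours of $Y_j\setminus X_j$, and put
\[
z=\big(x(a_1),\dots,x(a_s)\big).
\]
The edge $xy$ is coloured by the following rules.
\begin{description}
\item[Rule 1.] If $F(\sigma)_d=z_d$ for some $d$, take the least such $d$ and use the colour $a_d$.
\item[Rule 2.] Otherwise $\sigma\in L(z)$, and we use the colour $\gamma_{L(z)}(\sigma)$.
\end{description}
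Rule 1 gives a colour in $Y_j\setminus X_j$, and Rule 2 gives a colour in $X_j\setminus Y_j$. So the colouring is staged. Moreover, the end at which the colour has the earlier time is the follower under Rule 1, and the leader under Rule 2.

Suppose that $p,p',p''$ form a triangle of colour $c$. The three times of $c$ are distinct, so we may assume that
\[
j=p(c)<p'(c)<p''(c).
\]
By admissibility, $p$ splits from both $p'$ and $p''$ at stage $j$, whereas $p'$ and $p''$ split at the later stage $p'(c)$. Thus $p'|j=p''|j$. Consequently $p$ has the same role in the edges $pp'$ and $pp''$, and these two edges have the same set $B$ and the same colours $a_1,\dots,a_s$.

Assume first that $p$ is the follower. Both edges were then coloured by Rule 1, using the signature $\sigma$ of $p$ on $B$. If $c=a_d$, we get $p'(c)=F(\sigma)_d=p''(c)$, which is false.

Assume next that $p$ is the leader. Both edges were then coloured by Rule 2, using the same word $z=(p(a_1),\dots,p(a_s))$. So $\gamma_{L(z)}$ assigns $c$ to the signatures of both $p'$ and $p''$ on $B$. By Lemma \ref{lem:halve}(b), $c$ is not admissible for $p',p''$, although it is the colour of the edge between them.

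Both cases are impossible, and the theorem follows.
\end{proof}

\section{New Lower Bounds for $R_r(3)$ and $R_r(4)$}

Throughout this section $\lambda=\ln r$. We first choose the parameters in Theorem \ref{thm:main}.

\begin{proposition}\label{prop:proto}
Let $r$ be sufficiently large, and let $n\ge2$ be any divisor of $r$ with $n^2\lambda^3\le r$. Then there is a staged colouring of type $(n,r/n)$, with no monochromatic triangle, of order at least $\big(n/(23\lambda)\big)^r$.
\end{proposition}

\begin{proof}
Put $t=r/n$, so that $t\ge n\lambda^3$ and $t\ge\sqrt r$. Take $b=\lceil3\lambda\rceil$ and $s=\lceil10t/\lambda\rceil$. Then $2^b>r^2\ge n^4$. Also $\ln(nr)\le3\lambda/2$, so for large $r$
\[
2bn\ln(nr)\le3(3\lambda+1)n\lambda\le10n\lambda^2\le s\le11t/\lambda\le t .
\]
Hence Theorem \ref{thm:main} applies.

We have $(er/s)^s\le r^s\le e^{11t}$ and $n^b\le e^{b\lambda}=e^{o(t)}$, uniformly in $n$. Therefore $D^{1/t}\le(3e+o(1))\lambda$. The order is at least $\big(n/(eD^{1/t})\big)^r$, and $3e^2<23$.
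\end{proof}

\begin{theorem}\label{thm:three}
For all sufficiently large $r$,
\[
R_r(3)>\left(\frac{\sqrt r}{24(\ln r)^{5/2}}\right)^r .
\]
\end{theorem}

\begin{proof}
Put $n=\lfloor0.99\sqrt r/\lambda^{3/2}\rfloor$ and $r'=n\lfloor r/n\rfloor$. For large $r$ we have $n^2(\ln r')^3\le0.9801r\le r'$. Proposition \ref{prop:proto}, applied with $r'$ colours, gives
\[
R_r(3)>\Big(\frac n{23\lambda}\Big)^{r-n}=\Big(\frac n{23\lambda}\Big)^{r}e^{-o(r)},
\]
because $n\lambda=o(r)$. The result follows, since $23/0.99<24$.
\end{proof}

We turn to $k=4$, the case singled out in \cite{Rowley2} as resisting the template method. A triangle-free graph $V$ from Proposition \ref{prop:proto} now serves as a prototype. We take many partial copies of $V$, indexed by schedules, and colour the edges between copies using the same $r$ colours. The guesses must now identify two times for a colour, one in the indexing schedule and one in $V$.

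\begin{theorem}\label{thm:four}
There is an absolute constant $\kappa>0$ such that, for all sufficiently large $r$,
\[
R_r(4)>\left(\frac{\kappa\,r^{3/4}}{(\ln r)^{11/2}}\right)^r .
\]
\end{theorem}

\begin{proof}
Put $n=\lfloor r^{1/4}/\lambda^2\rfloor$ and $n'=\lfloor\sqrt r/(2\lambda^{3/2})\rfloor$. We discard fewer than $r^{3/4}$ colours to make $r$ a multiple of $nn'$. This changes the claimed bound only by a factor $e^{o(r)}$. For the new $r$ and $\lambda$ we still have $n\sim r^{1/4}/\lambda^2$ and $n'\sim\sqrt r/(2\lambda^{3/2})$. Define
\[
t=\frac rn,\quad t'=\frac r{n'},\quad q=nn',\quad b=\lceil5\lambda\rceil,\quad Q=\Big\lceil\frac{8t'}n\Big\rceil,\quad s=\Big\lfloor\frac t\lambda\Big\rfloor .
\]
Then $s\sim r^{3/4}\lambda$, whereas $n^2bQ=O(r^{3/4}\lambda^{1/2})$ and $qb^2\lambda=O(r^{3/4}\lambda^{-1/2})$. So for large $r$
\begin{equation}\label{eq:par}
n^2bQ\le s,\qquad 6qb^2\lambda\le s,\qquad q^4\le r^3<2^b .
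\end{equation}
Let $V$ be a staged colouring of type $(n',t')$, with no monochromatic triangle, of order at least $(n'/(23\lambda))^r$. Let $\Pi$ be the set of schedules of type $(n,t)$.

\medskip\noindent{\it Balanced pairs.}
Call $(x,v)\in\Pi\times V$ {\it balanced} if each class of $x$ meets each class of $v$ in at most $Q$ colours. Fix $v$ and choose $x$ uniformly. Any given $Q$ colours all lie in a given class of $x$ with probability at most $n^{-Q}$. So $(x,v)$ is unbalanced with probability at most
\[
nn'\binom{t'}Qn^{-Q}\le r(e/8)^Q<\tfrac12
\]
for large $r$, as $Q\ge r^{1/4}$. At least half of all pairs are therefore balanced.

\medskip\noindent{\it Outlines.}
Fix a partition of $[r]$ into {\it groups} $G_1,\dots,G_n$ of size $t$. Given $y\in\Pi$ and $B\subseteq[r]$, call $(i,h)\in[n]^2$ {\it large} if $|B\cap Y_i\cap G_h|\ge bQ$. Choose large pairs $(i_1,h_1),(i_2,h_2),\dots$ in turn. At each step take the lexicographically least large pair whose time $i$ exceeds all the times already chosen, and whose label $h$ has not yet been used. If $b$ steps are possible, the first $b$ pairs form the {\it outline} of $y$ on $B$. As with signatures, the entries with time less than $j$ are determined by $B$ and $y|(j-1)$.

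If the process stops in fewer than $b$ steps, then every large pair $(i,h)$ shares its time or its label with a chosen pair. Otherwise, let $l$ be the number of chosen times below $i$. The pair $(i,h)$ was eligible at step $l+1$, so that step was made and $i_{l+1}<i$, contrary to the definition of $l$. Hence, if there is no outline, all but at most $n^2bQ\le s$ colours of $B$ lie in the union of at most $b-1$ classes of $y$ and at most $b-1$ groups.

\medskip\noindent{\it The vertices.}
Let $\mathcal N_j(y)$ consist of the sets $P$ of size $t$ such that either $y$ has no outline on $P\setminus Y_j$, or $|P\setminus Y_j|<s$. In both cases, all but at most $s$ colours of $P$ lie in the union of at most $b$ classes of $y$ and at most $b$ groups. This union has at most $2bt$ members. Counting the choices of the union, and of the parts of $P$ outside and inside it, gives
\[
|\mathcal N_j(y)|\le n^{2b}\,(er/s)^s\,(2eb)^t\le n^{2b}e^t(2eb)^t\le(C\lambda)^t
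\]
for an absolute constant $C$.

Apply Lemma \ref{lem:select}, taking $\mu(x)$ to be the number of $v$ for which $(x,v)$ is balanced. The vertices of the compound graph $W$ are the balanced pairs $(x,v)$ with $x\in S$. By \eqref{eq:count},
\[
|W|\ge\frac12\Big(\frac n{eC\lambda}\Big)^r\Big(\frac{n'}{23\lambda}\Big)^r,
\]
which is a bound of the required form.

\medskip\noindent{\it The colouring.}
An {\it inner} edge joins $(x,v)$ to $(x,w)$, and receives the colour of $vw$ in $V$. All other edges are {\it outer}.

A {\it record} is a tuple $(\omega,\tau_1,\dots,\tau_b)$, in which $\omega$ is a sequence of $b$ pairs from $[n]^2$ with distinct labels, and each $\tau_l$ is a sequence of $b$ pairs from $[n']\times[r]$ with distinct labels. The set $\Sigma$ of records has size at most $r^{3b^2}$. By \eqref{eq:par} and Lemma \ref{lem:code}, there is a map $F:\Sigma\to([n]\times[n'])^s$ whose lists $L(z)$ have fewer than $q^2$ members.

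Consider an outer edge between $(x,v)$ and $(y,w)$, where $x,y$ split at $j$ and $x$ is the leader. Put $B=X_j\setminus Y_j$. As before, $Y_j\setminus X_j$ has at least $s$ colours, and we let $a_1<\dots<a_s$ be the least $s$ of them. Define the word $z$ by $z_d=(x(a_d),v(a_d))$.

The follower $y$ has an outline $\omega=((i_1,h_1),\dots,(i_b,h_b))$ on $B$. Each set
\[
B_l=B\cap Y_{i_l}\cap G_{h_l}
\]
has at least $bQ$ colours, all in one class of $y$. Since $(y,w)$ is balanced, $w$ takes at least $b$ values on $B_l$, and so has a signature $\tau_l$ on $B_l$. Put $\sigma=(\omega,\tau_1,\dots,\tau_b)$. The edge is coloured as follows.
\begin{description}
\item[Rule 1.] If $F(\sigma)_d=z_d$ for some $d$, take the least such $d$ and use the colour $a_d$.
\item[Rule 2.] Otherwise $\sigma\in L(z)$. Let $\Omega$ be the set of first components of the records in $L(z)$, and let $l$ be the position for which $h_l=\gamma_\Omega(\omega)$. Let $T$ be the set of components $\tau_l$ of those records in $L(z)$ whose first component is $\omega$. Use the colour $\gamma_T(\tau_l)$, which lies in $B_l$.
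\end{description}
Both $\Omega$ and $T$ have fewer than $q^2$ members, so Lemma \ref{lem:halve} applies to them by \eqref{eq:par}. Under either rule the colour is admissible for $x,y$. Again it has its earlier time at the follower under Rule 1, and at the leader under Rule 2.

\medskip\noindent{\it The clique number.}
We claim that there is no triangle of colour $c$ with vertices $p=(x,v)$, $p'=(y,w)$ and $p''=(y',w')$ in which $y(c)$ and $y'(c)$ both exceed $j=x(c)$.

Suppose that there is. The edges $pp'$ and $pp''$ are outer, and $x$ splits from both $y$ and $y'$ at $j$. Either $y=y'$, or they split at $\min(y(c),y'(c))>j$. In both cases $y|j=y'|j$. So $p$ has the same role in the two edges, and they have the same $B$ and the same $a_1,\dots,a_s$.

If $p$ is the follower, Rule 1 was used for both edges with the same record. Hence $y(c)=y'(c)$ and $w(c)=w'(c)$. The first equality prevents $p'p''$ from being an outer edge of colour $c$. As $V$ is staged, the second prevents it from being an inner one.

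If $p$ is the leader, Rule 2 was used for both edges with the same $z$, and hence the same $\Omega$. Let $\omega,\omega'$ be the outlines of $y,y'$ on $B$, and let $G_h$ be the group containing $c$. Then $\gamma_\Omega(\omega)=\gamma_\Omega(\omega')=h$, and the entries with label $h$ in $\omega$ and $\omega'$ are $(y(c),h)$ and $(y'(c),h)$ respectively. There are two possibilities.

If $y\ne y'$, we may assume that they split at $y(c)<y'(c)$. The entries preceding $(y(c),h)$ in $\omega$ have earlier times, so $\omega'$ begins with the same entries. By Lemma \ref{lem:halve}(a), $(y(c),h)$ is also an entry of $\omega'$. Thus $y'(c)=y(c)$, a contradiction.

If $y=y'$, the two edges have the same $\omega$, $l$, $B_l$ and $T$. So $\gamma_T$ assigns $c$ to the signatures of both $w$ and $w'$ on $B_l$. By Lemma \ref{lem:halve}(b), $c$ is not admissible for $w,w'$, and so is not the colour of the inner edge $p'p''$. This contradiction establishes the claim.

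Finally, take a clique of colour $c$ in $W$, and let $j$ be the least value of $x(c)$ over its vertices $(x,v)$. The vertices attaining $j$ are joined to one another by inner edges. They therefore give a monochromatic clique in $V$, and there are at most two of them. By the claim, the clique has at most one further vertex. So $W$ contains no monochromatic $K_4$.
\end{proof}

\section{Updated Table of Growth Exponents}

Bounds for larger cliques follow from Abbott's product \cite{Abbott}. Take two $r$-coloured complete graphs whose monochromatic cliques have at most $a$ and $a'$ vertices respectively, and replace each vertex of the first by a copy of the second. A monochromatic clique of the result meets at most $a$ copies, each in at most $a'$ vertices. The orders multiply, so
\[
\alpha(aa'+1)\ge\alpha(a+1)+\alpha(a'+1).
\]

\begin{corollary}
Let $k\ge3$ and $j=\lfloor\log_2(k-1)\rfloor$. Then $\alpha(k)\ge j/2$. If $k-1\ge3\cdot2^{j-1}$, then $\alpha(k)\ge j/2+1/4$.
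\end{corollary}

\begin{proof}
Take the product of $j$ graphs from Theorem \ref{thm:three}. For the second statement, replace one factor by the graph from Theorem \ref{thm:four}.
\end{proof}

Table \ref{tab} compares these values with the exponent $j/3$ that the same product gives from \eqref{eq:old}.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|ccccccc}
$k$ & 3 & 4 & 5 & 6 & 7 & 8 & 9\\ \hline
From \cite{OpenAI} & $1/3$ & $1/3$ & $2/3$ & $2/3$ & $2/3$ & $2/3$ & $1$\\
This paper & $\mathbf{1/2}$ & $\mathbf{3/4}$ & $\mathbf{1}$ & $\mathbf{1}$ & $\mathbf{5/4}$ & $\mathbf{5/4}$ & $\mathbf{3/2}$
\end{tabular}
\caption{\label{tab}Lower bounds on the growth exponent $\alpha(k)$.}
\end{table}

No better guessing strategy can raise the entry for $k=3$ within the class of staged colourings. To prove this we use sunflowers. A family of distinct sets is a {\it sunflower} if all its pairwise intersections are equal, and its {\it petals} are what remains of the sets when this intersection is removed. Bell, Chueluecha and Warnke \cite{BCW}, refining the theorem of Alweiss, Lovett, Wu and Zhang \cite{ALWZ}, proved that there is an absolute constant $C_0$ with the following property. For $p\ge2$ and $d\ge1$, any family of more than $(C_0\,p\ln(2d))^d$ distinct sets of size $d$ contains a sunflower with $p$ petals. (The case $d=1$ is trivial.)

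\begin{proposition}\label{prop:upper}
There is an absolute constant $C$ such that every staged colouring with $r\ge2$ colours and no monochromatic triangle has order at most $(C\sqrt r\ln r)^r$.
\end{proposition}

\begin{proof}
Let the type be $(n,t)$, and put $M=C_1t(\ln r)^2$, where $C_1$ is a large absolute constant and in particular $M\ge32t$. We show by induction on $m$ that a vertex set $S$ whose edges use at most $m$ colours has $|S|\le M^m$. The order is then at most $\min(n,M)^r\le(nM)^{r/2}$, which is the assertion.

The case $m=0$ is clear. Let the set $Z$ of colours used in $S$ have size $m\ge1$. Let $j$ be the first stage at which two members of $S$ split, and divide $S$ into {\it blocks} according to the class $X_j$. Call $X_j\cap Z$ the {\it palette} of the block. An edge between two blocks has its colour in exactly one of their palettes, so the palettes are distinct. No colour of a palette is used inside its own block. A block whose palette has size $d\ge1$ therefore has at most $M^{m-d}$ vertices.

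We use repeatedly the fact that the neighbourhood of a vertex in colour $c$ contains no edge of colour $c$. If some block has an empty palette, a vertex of another block divides it into at most $t$ such neighbourhoods. So it has at most $tM^{m-1}\le M^m/4$ vertices.

Call a block with a palette of size $d\ge1$ {\it small} if it has at most $M^m/(4r)^d$ vertices. There are at most $r^d$ palettes of size $d$, so the small blocks contain at most $M^m/3$ vertices in all.

Fix $d$ with $1\le d\le t$, and put $f=\lceil d\log_2(4r)\rceil$. Suppose that $2f+1$ blocks that are not small have palettes of size $d$ forming a sunflower. Choose one vertex uniformly and independently from each of them. Direct each edge between chosen vertices towards the end whose petal contains its colour. Some vertex always has out-degree at least $f$. By averaging, there are a block $S'$ and a choice of the other $2f$ vertices such that at least $|S'|/(2f+1)$ vertices of $S'$ have out-degree at least $f$.

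Classify these vertices by $f$ of their out-neighbours and the colours of the corresponding edges. There are at most $4^fd^f$ classes. The petals are disjoint, so each non-empty class omits $f$ distinct colours of $Z$. Hence
\[
|S'|\le(2f+1)(4d)^fM^{m-f}\le(2f+1)8^{-f}M^m\le2^{-f}M^m\le M^m/(4r)^d,
\]
and $S'$ is small after all.

There is thus no such sunflower. The number of blocks that are not small and have a palette of size $d$ is therefore at most $(C_0(2f+1)\ln(2d))^d$, which is at most $(M/4)^d$ if $C_1$ is large enough. Summing over $d$, these blocks contain at most $M^m/3$ vertices. Altogether $|S|\le(\frac14+\frac13+\frac13)M^m<M^m$.
\end{proof}

\section{Some Conclusions}

In a template construction each compounding step brings in new colours and multiplies the order by a fixed factor. In a staged construction every colour remains available until it is given up, so each colour contributes a factor close to the number of stages. The size of the classes limits that number, and the adaptive guesses of Lemma \ref{lem:halve} reduce the necessary size from about $n^2$ to about $n$.

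Theorem \ref{thm:three} and Proposition \ref{prop:upper} together show that the largest triangle-free staged colouring with at most $r$ colours has order $r^{(1/2+o(1))r}$. The value of $\alpha(3)$ remains undetermined between $1/2$ and $1$, and any further increase in the lower bound will need colourings of a different kind.

Unlike those of \cite{Rowley2}, the graphs built here are not linear, so they give no new bound for the Schur numbers. The results are also asymptotic, and we claim no improvement for any small Ramsey number. We do not know whether linear Ramsey graphs for a fixed clique size can grow superexponentially in the number of colours.

\end{document}
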